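# Regularity of weak $n/p$-harmonic maps into arbitrary closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s<n$ and $p=n/s$. We prove that every critical point of $\int_{\mathbb R^n}|(-\Delta)^{s/2}u|^p$ among maps into a smooth closed manifold belongs to $C^{s+\varepsilon_0}$ for some $\varepsilon_0>0$. For $p>2$ and general targets, continuity was known only under the additional hypothesis $(-\Delta)^{s/2}u\in L^{(p,2)}$ of Da Lio and Schikorra.

## 1. Introduction

Let $n\ge1$, $0<s<n$, $p=n/s$ and $D=(-\Delta)^{s/2}$. Let $\mathcal N\subset\mathbb R^N$ be a smooth closed submanifold, and let $\Pi(y)$ be the orthogonal projection onto $T_y\mathcal N$. A measurable map $u:\mathbb R^n\to\mathcal N$ with $Du\in L^p$ is *weakly $n/p$-harmonic* if it solves the Euler–Lagrange equation of $\int|Du|^p$:
$$\int |Du|^{p-2}Du\cdot D(\Pi(u)\varphi)=0\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^n,\mathbb R^N).\tag{1.1}$$

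**Previous results.** For $p=2$, Hölder continuity is due to Da Lio and Rivière [2, 3] when $n=1$, and to Da Lio [1] and Schikorra [13] in higher dimensions. Da Lio and Schikorra proved it for all $p$ when $\mathcal N$ is a sphere [4]. For general targets they proved it in [5] for $p\le2$, and for $p>2$ under the extra assumption $Du\in L^{(p,2)}$. They left open whether this assumption is needed. To my knowledge, [5] is the best previous result for general targets. The recent work [8] treats Gagliardo-type energies and spherical targets.

The proof in [5] reduces (1.1) to a system with an antisymmetric potential. For the local $n$-Laplace analogue, Martino and Schikorra [10] proved continuity under similar Lorentz assumptions. Martino and Schikorra [11] and Schlagenhauf [14] then showed that, in that setting, antisymmetry with critical Lebesgue integrability does not give continuity.

**Theorem 1.** *There is $\varepsilon_0=\varepsilon_0(n,s)>0$ with the following property. For every smooth closed $\mathcal N$ and every weakly $n/p$-harmonic map $u:\mathbb R^n\to\mathcal N$, the function $Du$ is bounded and uniformly $\varepsilon_0$-Hölder continuous. Consequently $u$ belongs to the Hölder–Zygmund space $C^{s+\varepsilon_0}(\mathbb R^n)$.*

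This improves [5] in two ways.

1. The Lorentz hypothesis is removed for every $p>2$. No minimality, stationarity or smallness is assumed.
2. For every $1<p<\infty$, Hölder continuity with an unspecified exponent is improved to regularity of order greater than $s$.

The norm bounds depend on $u$, as they must by scale invariance. We make no claim about the different energy $\int|\nabla u|^n$.

**Method.** We study the tangential part $v$ of $|Du|^{p-2}Du$.

- Balls where the oscillation of $v$ fails to decay are called *peaks*. Their heights satisfy an $\ell^\theta$ packing bound with $\theta<1$ (§§3–4).
- If arbitrarily small peaks exist, there are annuli across which the flux of $Dv$ loses a fraction $\eta$ of its length, while the peaks in the annulus have total relative height only $O(\eta^{1/\theta})$ (§§5–6).
- Dilation invariance of the energy gives an approximate Pohozaev identity. It bounds the loss by $O(\eta^{1/\theta})$, a contradiction (§7).

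The last step uses the variational structure, which a general antisymmetric system lacks. The gauge in §3 is modelled on Tao's scale-by-scale gauge for wave maps [16]. Section 5 uses a Cartan-type covering and the cutoffs of Harvey and Polking [7]. The atomicity argument in §6 is in the spirit of Lions [9].

## 2. Notation and standard facts

Fix a solution $u$. Constants may depend on $n,s,\mathcal N,u$, but never on the balls considered. Put $\Pi^\perp=\mathrm{Id}-\Pi$ and
$$d=n-s=s(p-1)=n/p',\quad f=Du,\quad w=|f|^{p-2}f,\quad v=\Pi(u)w,\quad f^\perp=\Pi^\perp(u)f.$$

**The radii $r,\rho,\ell,R$ always belong to $2^{\mathbb Z}$**, including in sums and suprema. We write $(\phi)_{x,r}$ for the mean over $B(x,r)$. Fix an even integer $K>2n$ and set $[\phi]_\ell=\sum_{i\le K}\ell^i|\nabla^i\phi|$.

Let $\pi\in C_c^\infty(\mathbb R^N,\mathbb R^N)$ agree with the nearest point projection near $\mathcal N$. Then $d\pi=\Pi$ on $\mathcal N$. Let $I=c_0|x|^{-d}$ be the Riesz kernel, so that $DI=\delta_0$. Fix a radially nonincreasing $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$.

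The rescaling $u\mapsto u(x_0+r\,\cdot)$ preserves (1.1) and $\|f\|_p$. It multiplies $f$ by $r^s$, and $v,w$ by $r^d$.

Let $u_\ell$ be the mollification of $u$ at scale $\ell$ by a Schwartz function whose Fourier transform has compact support and equals $1$ near $0$. Then $u_\ell-u_{2\ell}=\ell^s\psi_\ell*f$, where $\psi_\ell=\ell^{-n}\psi(\cdot/\ell)$ and $\hat\psi\in C_c^\infty(\mathbb R^n\setminus\{0\})$.

We use the following standard facts [6, 12, 15].

**(F1)** The operator $D$ is defined by duality on $L^1((1+|x|)^{-n-s}dx)$. Off the origin its kernel is a multiple, possibly zero, of $|x|^{-n-s}$. Moreover,
$$|D\phi(x)|\lesssim\ell^{-s}\sup_{B(x,\ell)}[\phi]_\ell+\int_{|y-x|>\ell}\frac{|\phi(y)|}{|x-y|^{n+s}}\,dy.$$

**(F2)** For $1<t<\infty$ and finite sums of smooth $z_\ell$,
$$\Big\|D\sum z_\ell\Big\|_t\lesssim\Big\|\Big(\sum\ell^{-2s}[z_\ell]_\ell^2\Big)^{1/2}\Big\|_t,\qquad \Big\|\Big(\sum[\psi_\ell*\phi]_\ell^2\Big)^{1/2}\Big\|_t\lesssim\|\phi\|_t.$$
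These follow from the Littlewood–Paley and Fefferman–Stein inequalities. For the first, note that the piece of $Dz_\ell$ at scale $R$ is bounded by $\min\{(\ell/R)^s,(R/\ell)^{K-s}\}$ times the maximal function of $C\ell^{-s}[z_\ell]_\ell$.

**(F3)** The space $X$ with the dilation-invariant norm $\|\phi\|_X=\|\phi\|_\infty+\|D\phi\|_p$ is an algebra. If $\Phi$ is smooth with all derivatives bounded and $1<t<p$, then
$$\|\Phi(\phi)-\Phi(0)\|_X\lesssim(1+\|\phi\|_\infty)^K\|\phi\|_X,\qquad\|\phi z\|_{H^{s,t}}\lesssim\|\phi\|_X\|z\|_{H^{s,t}}.$$
The first bound follows from (F2) by Meyer's telescoping argument. The second is the fractional Leibniz rule combined with Sobolev embedding.

Call $\phi$ *tangent* if $\Pi(u)\phi=\phi$. By mollification, (F3) and weak convergence, (1.1) gives
$$\int w\cdot D\phi=0\qquad\text{for all compactly supported tangent }\phi\in X.\tag{2.1}$$

Fix exponents
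$$\max(1,p-1)<m_0<m<p,\qquad q=\frac m{p-1}\in(1,p'),\qquad 1<b<\min(m,q).$$
Then fix $\gamma\in(0,\frac12)$ so small that
$$s\gamma<1,\qquad\max(1,p-1)+\gamma<m_0,\qquad q(p-1+\gamma)\le p.$$
Put $\tau=d+s\gamma/4$. Note that $n/b>n/q>d$. Define
$$h(x,r)=\sup_{R\ge r}(|f|^{m_0})_{x,R}^{1/m_0},\quad H(x)=\sup_rh(x,r),\quad a(x,r)=r^sh(x,r),\quad d\mu=H^pdx.$$
Then $|f|\le H$ and $\mu$ is finite. The function $a$ is bounded, and $a(x,r)\to0$ uniformly as $r\to0$. We have $h(y,r)\simeq h(x,r)$ if $|x-y|\lesssim r$. Kolmogorov's inequality gives
$$(H^t)_{x,R}\lesssim h(x,r)^t\qquad(R\ge r,\ 0<t<m_0).\tag{2.2}$$

## 3. A gauge estimate with a power gain

### Frozen coefficients

We have
$$[u_\ell-u_{2\ell}]_\ell\lesssim a(\cdot,\ell)\lesssim\min(1,\ell^sH)\le(\ell^sH)^\gamma.$$
Summing over smaller scales gives $|u-u_\ell|\lesssim(\ell^sH)^\gamma$ a.e. Summing over larger scales, and using $s\gamma<1$, gives $\ell^i|\nabla^iu_\ell|\lesssim(\ell^sH(x))^\gamma$ on $B(x,4\ell)$ for $1\le i\le K$.

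Let $\Phi$ be smooth, $P_\ell=\Phi(u_\ell,u_{2\ell})$ and $P=\Phi(u,u)$. Then $[P_\ell]_\ell\lesssim1$, and for a.e. $x$,
$$\begin{aligned}{}[P_\ell-P(x)]_\ell(y)&\lesssim\ell^{s\gamma}H(x)^\gamma&&(|y-x|\le4\ell),\\ |P_\ell(y)-P(x)|&\lesssim|x-y|^{s\gamma}(H(x)^\gamma+H(y)^\gamma)&&(|y-x|\ge\ell).\end{aligned}\tag{3.1}$$
If $[z]_\ell\lesssim a(\cdot,\ell)$, it follows from (F1) that
$$|D((P_\ell-P(x))z)(x)|\lesssim\ell^{s\gamma-s}H(x)^\gamma a(x,\ell).\tag{3.2}$$
Indeed, by $|z|\lesssim\ell^sH$ and (2.2), the region $|y-x|\simeq R\ge\ell$ contributes at most $CR^{s\gamma-s}H(x)^\gamma a(x,\ell)$. We sum such bounds using
$$\sum_\ell\ell^{s\gamma-s}\min(\omega,\ell^sT)\lesssim\omega^\gamma T^{1-\gamma}.\tag{3.3}$$

Set $A(x,r)=1+\sup_{R\ge r}(|v|^q)_{x,R}^{1/q}$.

**Lemma 2.** *For every $r$ and a.e. $x$,*
$$|f^\perp-\Pi^\perp(u)D\pi(u_r)|(x)\lesssim H(x)^\gamma\sum_{\ell<r}\ell^{s\gamma-s}a(x,\ell),\tag{3.4}$$
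$$|f^\perp(x)|\lesssim\Big(\sup_{\ell\le r}a(x,\ell)\Big)^\gamma H(x)+H(x)^\gamma h(x,r)^{1-\gamma}.\tag{3.5}$$
*Moreover, for all $x$ and $R\ge r$,*
$$(|w|^q)_{x,R}\le(H^m)_{x,R}\lesssim A(x,r)^q,\qquad a(x,r)^{p-1}\lesssim r^dA(x,r).\tag{3.6}$$

*Proof.* Write $\pi(u_\ell)-\pi(u_{2\ell})=P_\ell(u_\ell-u_{2\ell})$, where $P_\ell$ is the mean of $d\pi$ on the segment from $u_{2\ell}$ to $u_\ell$. Here $P=\Pi(u)$, which is annihilated by $\Pi^\perp(u)$. Apply (3.2) and sum over $\ell<r$. Since $D\pi(u_\ell)\rightharpoonup f$ in $L^p$ as $\ell\to0$, we get (3.4).

Let the radius in (3.4) tend to infinity, using $|D\pi(u_R)|\lesssim R^{-s}$. Split the resulting sum at $r$. For $\ell>r$ we have $a(x,\ell)\lesssim\min(1,\ell^sh(x,r))$, so (3.3) gives (3.5).

Taking $r$ small in (3.5) shows that $|f^\perp|\le\varepsilon H+C_\varepsilon$ for every $\varepsilon>0$. Also
$$|f|\le2|f^\perp|+(2|v|)^{1/(p-1)}.$$
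The maximal theorem gives $\sup_{R\ge r}(H^m)_{x,R}\lesssim\sup_{R\ge r}(|f|^m)_{x,R}<\infty$. Absorbing the term containing $\varepsilon$ proves (3.6). ∎

### Transport across scales

Define
$$G(x,r)=\sup\Big\{\Big|\int v\cdot D\varphi\Big|:\varphi\in C_c^\infty(B(x,r),\mathbb R^N),\ [\varphi]_r\le1\Big\}.$$

**Proposition 3.** *There are $r_*\in(0,1]$ and $\beta\in(0,p-1)$ with the following property. Suppose $r\le r_*$ and $a(x,\ell)\le\omega\le1$ for all $x\in B(x_0,2r)$ and $\ell\le r$. Then*
$$G(x_0,r)\lesssim\omega^\beta\mu(B(x_0,2r))+a(x_0,r)^{p-1+\gamma}.$$

*Proof.* Write $B=B(x_0,r)$, $h=h(x_0,r)$ and $a=a(x_0,r)$, and let $\varphi$ be as in the definition of $G$.

Averaging the first line of (3.1) in $x$ gives $\operatorname{dist}(u_\ell(y),\mathcal N)\lesssim a(y,\ell)^\gamma$. Hence, for small $r_*$, the orthogonal projections $\Pi_\ell=\Pi(\pi(u_\ell))$ are defined for all $\ell\le r_*$.

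By (F1) and (3.1), $|D((\Pi(u(x))-\Pi_r)\varphi)(x)|$ is at most $Cr^{s\gamma-s}H(x)^\gamma$ on $2B$. Outside $2B$ it is at most
$$Cr^n|x-x_0|^{s\gamma-n-s}(H(x)^\gamma+h^\gamma).$$
Integrate against $|w|\le H^{p-1}$ and use (2.2). This gives
$$\int v\cdot D\varphi=\int w\cdot D(\Pi_r\varphi)+O(a^{p-1+\gamma}).\tag{3.7}$$

Next consider any functions $z_\ell$, $\ell<r$, supported in $B$ and satisfying $[z_\ell]_\ell\lesssim[u_\ell-u_{2\ell}]_\ell$. The series $z=\sum z_\ell$ converges in $L^p$. Its sum and partial sums satisfy
$$\|Dz\|_p\lesssim\mu(2B)^{1/p},\qquad\|Dz\|_{L^1(2B)}\lesssim r^nh,\qquad\int_{(2B)^c}|w||Dz|\lesssim a^p.\tag{3.8}$$
To see this, note that $[\psi_\ell*(f1_{(2B)^c})]_\ell\lesssim(\ell/r)h$ on $B$. Thus (F2) gives
$$\|Dz\|_t\lesssim\|f\|_{L^t(2B)}+r^{n/t}h.$$
The choices $t=p$ and $t=m_0$ give the first two bounds. The third follows from $\|z\|_1\lesssim r^{n+s}h$ and (F1). Neither (3.7) nor (3.8) uses the hypothesis on $\omega$.

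Now set
$$\phi_r=\Pi_r\varphi,\qquad\phi_\ell=\Pi_\ell\phi_{2\ell},\qquad z_\ell=\phi_{2\ell}-\phi_\ell=(\Pi_{2\ell}-\Pi_\ell)\phi_{2\ell}\quad(\ell<r).$$
In the Leibniz expansion of $\nabla^i\phi_\ell$, the undifferentiated projections have norm at most one. Therefore $|\nabla^i\phi_\ell|\lesssim(\sum_{\rho\ge\ell}\rho^{-1})^i\lesssim\ell^{-i}$, and (3.8) applies. The limit $\lim_{\ell\to0}\phi_\ell=\phi_r-z$ is tangent and belongs to $X$. By (2.1),
$$\int w\cdot D(\Pi_r\varphi)=\int w\cdot Dz.$$
By (3.8), it remains to estimate the last integral over $2B$.

Since $\Pi_\ell z_\ell=0$, (3.2) and (3.3) give $|\Pi(u)Dz|\lesssim\omega^\gamma H$ on $2B$. So the tangential part $v$ contributes at most $C\omega^\gamma\mu(2B)$.

For the normal part, use $|w-v|\le H^{p-1-t}|f^\perp|^t$ with $t=\min(1,p-1)$, and distinguish two regions.

- Where $H^{p-1}>\omega^{-1/2}h^{p-1}$, (3.5) gives $|w-v|\lesssim\omega^\beta H^{p-1}$ for a small $\beta>0$. By Hölder's inequality and (3.8), this region contributes at most $C\omega^\beta\mu(2B)$.
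- The rest of $2B$ contributes at most $C\omega^{-1/2}h^{p-1}r^nh=C\omega^{-1/2}a^p\le Ca^{p-1/2}$.

Since $\gamma<\frac12$, the proposition follows. ∎

## 4. Peaks and their packing

Define
$$e(x,r)=\sup_{B(y,\rho)\subset B(x,r)}\rho^d\big(|v-(v)_{y,\rho}|^q\big)_{y,\rho}^{1/q},$$
$$\tilde e(x,r)=r^\tau+\sup_{R\ge r}(r/R)^\tau e(x,R),\qquad F(x,r)=r^dA(x,r)+\tilde e(x,r).$$
Since $v\in L^{p'}$, the function $e$ is bounded, and $e,\tilde e\to0$ uniformly as $r\to0$. Telescoping of means gives
$$A(y,\ell)\lesssim A(y,r)+\sum_{\ell\le\rho\le r}\rho^{-d}e(y,\rho),\qquad G\lesssim\tilde e.\tag{4.1}$$
The second bound also uses $\int D\varphi=0$, (F1) and $\tau-d<s$.

Two dyadic constants, a large $R_0$ and then a small $r_0\le r_*/R_0$, will be fixed in Lemma 4. Call $(x,r)$ a **peak of height** $g=e(x,r)$ if
$$r\le r_0,\qquad g\ge r^\tau,\qquad e(x,R)\le(R/r)^\tau g\quad\text{for all }R\ge r.$$

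For a peak and a ball $B(y,\rho)\subset B(x,R_0r)$, we have $e(y,R)\lesssim\min\{1,g\max(1,R/r)^\tau\}$ for all $R$. Insert this in (4.1) and let the outer radius tend to infinity. With constants depending on $R_0$ but not on $r_0$, we obtain
$$\tilde e(y,\rho)\lesssim g,\qquad F(y,\rho)\lesssim g+(\rho/r)^dg^{d/\tau},\qquad a(y,\rho)\lesssim g^{s/\tau}.\tag{4.2}$$

Let $\zeta_0=(\chi-\chi(2\,\cdot))I\in C_c^\infty(B_1)$ and $G_0(z,\ell)=|\langle Dv,\zeta_0((\cdot-z)/\ell)\rangle|$. Clearly $G_0\lesssim G$.

**Lemma 4.** *Let $\theta=1-s\beta/\tau\in(0,1)$. One can choose $L\in2^{\mathbb N}$, $R_0=32L$ and $r_0$ so that every peak satisfies*
$$g^\theta\lesssim\mu(B(x,R_0r)).\tag{4.3}$$
*Moreover, for some $B(y,\rho)\subset B(x,r)$,*
$$g\lesssim\sum_{\ell\le L\rho}(\rho/\ell)^d\big(G_0(\cdot,\ell)^q\big)_{y,\rho}^{1/q}.\tag{4.4}$$

*Proof.* Choose $B(y,\rho)$ realizing at least half of the supremum defining $g$, and rescale it to $B_1$. Then $e(0,R)\le2^\tau R^\tau g$ for $R\ge1$.

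The function $\mathcal K=D((1-\chi)I)=\delta_0-D(\chi I)$ is smooth and has integral one. It satisfies $|\nabla^i\mathcal K|\lesssim(1+|x|)^{-n-s-i}$. For $\mathcal K_\ell=\ell^{-n}\mathcal K(\cdot/\ell)$ we have
$$\mathcal K_{\ell/2}-\mathcal K_\ell=\ell^{-d}D(\zeta_0(\cdot/\ell)).$$
Hence, almost everywhere,
$$|v-v*\mathcal K_L|\le\sum_{\ell\le L}\ell^{-d}G_0(\cdot,\ell).$$
The growth bound on $e$ gives $|\nabla(v*\mathcal K_L)|\le CL^{\tau-d-1}g$ on $B_1$, with $C$ independent of $L$ and $R_0$. Since $\tau-d<1$, a large fixed $L$ gives (4.4).

By (4.2), Proposition 3 applies to every term in (4.4) with $\omega=Cg^{s/\tau}$, provided $r_0$ is small. Since $n/q>d$,
$$\sum_{\ell\le L}\ell^{-d}\|\mu(B(\cdot,2\ell))\|_{L^q(B_1)}\lesssim\sum_{\ell\le L}\ell^{n/q-d}\mu(B_{3L})\lesssim\mu(B_{3L}).$$
For the other term,
$$\ell^{-d}a(\cdot,\ell)^{p-1+\gamma}\le H^{p-1}\min(\omega,\ell^sH)^\gamma.$$
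By (3.6), (4.2) and $q(p-1+\gamma)\le p$, its $L^q(B_1)$ norm is at most $C\min(\omega^{p-1+\gamma},\ell^{s\gamma})$. Summing and scaling back,
$$g\lesssim g^{s\beta/\tau}\mu(B(x,R_0r))+g^{(d+s\gamma)/\tau}(1+|\log g|).$$
Since $d+s\gamma>\tau$, the last term is absorbed when $r_0$ is small. ∎

For an open set $O$, define
$$S(O)=\sup\sum_i g_i^\theta,\qquad\Sigma(O)=S(O)^{1/\theta}.$$
The supremum is over finite families of peaks whose balls $B(x_i,R_0r_i)$ are disjoint and contained in $O$. By (4.3), $S$ is finite. Both $S$ and $\Sigma$ are monotone and superadditive on disjoint sets. In particular, $\sum_iS(O_i)\lesssim S(O)$ if the sets $O_i\subset O$ split into boundedly many disjoint families, and likewise for $\Sigma$.

For $\ell\le r\le R_0r_0$ we have
$$\tilde e(y,\ell)\lesssim(\ell/r)^\tau\tilde e(y,r)+\sum_{\ell\le\rho\le r}(\ell/\rho)^\tau\Sigma(B(y,\rho)).\tag{4.5}$$
Indeed, let $\rho\ge\ell$ maximize $\rho^{-\tau}e(y,\rho)$. If $R_0\rho>r$ or $e(y,\rho)<\rho^\tau$, the first term suffices. Otherwise $(y,\rho)$ is a peak, and $e(y,\rho)\le\Sigma(B(y,R_0\rho))$.

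Combining (4.1) and (4.5), and using $\tau>d$, gives
$$A(y,\ell)\lesssim r^{-d}F(y,r)+\sum_{\ell\le\rho\le r}\rho^{-d}\Sigma(B(y,\rho)).\tag{4.6}$$

## 5. Truncation

The next lemma removes the large values of $w$ from the equation at a cost controlled by $\Sigma$.

**Lemma 5.** *There is $C_0$ with the following property. Let $B=B(x,r)$ with $r\le R_0r_0$, and let $\Sigma=\Sigma(4B)$ and $T\ge F(x,r)+\Sigma$. Suppose $E\subset2B$ is measurable and*
$$r^d|w|>C_0T\ \text{ on }E,\qquad r^d|w|\le C_1T\ \text{ on }2B\setminus E.$$
*Then, with constants depending also on $C_1$,*
$$r^{d-n/b}\|w\|_{L^b(E)}\lesssim\Sigma,\qquad r^{s-n/b}\|f\|_{L^b(E)}\lesssim T^{1/(p-1)}\,\Sigma/T,\tag{5.1}$$
*and every tangent $\phi\in X$ supported in $B$ satisfies*
$$\Big|\int_{E^c}w\cdot D\phi\Big|\lesssim\Sigma\|\phi\|_X.\tag{5.2}$$

*Proof.* Rescale $B$ to the unit ball, multiplying $A$ by $r^d$. If $\Sigma=0$, then (4.6) and (3.6) give $|w|\lesssim T$ on $2B$. So $E$ is null for large $C_0$, and (2.1) applies.

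Assume $\Sigma>0$. Call $y\in2B$ *bad* if, for some $\ell\le1$,
$$S(B(y,\ell))>S(4B)\,\ell^dT/\Sigma.$$
Let $\ell_y$ be the largest such radius; necessarily $\ell_y<1$. At each radius $\rho\le1$ where this inequality fails,
$$\Sigma(B(y,\rho))\le\Sigma\min\{1,(\rho^dT/\Sigma)^{1/\theta}\}.$$
Since $\theta<1$, these bounds, multiplied by $\rho^{-d}$, have sum at most $CT$. Thus (4.6) and (3.6) give $|w|\lesssim T$ at almost every point of $2B$ that is not bad. They also give $A(y,\ell_y)\lesssim T$ at every bad point.

Choose disjoint balls $B(y_i,\ell_i)$, with $\ell_i=\ell_{y_i}$ nonincreasing, such that the balls $B^i=B(y_i,5\ell_i)$ cover the bad points. For large $C_0$ they cover $E$ up to a null set. Superadditivity and (3.6) give
$$\sum_i\ell_i^d\le\Sigma/T,\qquad\int_{B^i}|w|^q=\int_{B^i}|f|^m\lesssim T^q\ell_i^n.\tag{5.3}$$
Since $b<\min(m,q)$ and $n/b>d$, Hölder's and Minkowski's inequalities give (5.1).

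For (5.2), set
$$\chi_i=\chi\Big(\frac{\cdot-y_i}{20\ell_i}\Big),\qquad P_j=\prod_{i\le j}(1-\chi_i),\qquad\varphi_i=P_{i-1}\chi_i.$$
The supports of the $\chi_i$ of any one size have bounded overlap. The Leibniz rule therefore gives $[P_j]_{\ell_j}+[\varphi_j]_{\ell_j}\lesssim1$. Testing (2.1) with $P_j\phi$ yields
$$\int_{E^c}w\cdot D\phi=\sum_{i\le j}\int_{E^c}w\cdot D(\varphi_i\phi)-\int_Ew\cdot D(P_j\phi).$$

Normalize $\|\phi\|_X=1$. Using (F3) on $8B^i$ and (F1) outside it, we get $\|D(\varphi_i\phi)\|_1\lesssim\ell_i^d$. Outside $2B$ we also have $|D(\varphi_i\phi)(y)|\lesssim\ell_i^n|y|^{-n-s}$. By the bound on $2B\setminus E$ and (3.6), the $i$th summand is $O(T\ell_i^d)$. The sum is therefore $O(\Sigma)$.

For $i\le j$, the function $P_j\phi$ vanishes on $2B^i$, so $|D(P_j\phi)|\lesssim\ell_i^{-s}$ on $B^i$. By (5.3), these balls contribute $O(\Sigma)$ to the last integral. This finishes the proof if the family is finite.

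If it is infinite, split $\phi$ into its mollification at scale $\ell_j$ and a remainder $\phi'$. Then $\ell_j^{-s}\|\phi'\|_p+\|D\phi'\|_p\lesssim1$. Since $[P_j]_{\ell_j}\lesssim1$, the function $D(P_j\phi)$ is the sum of a function bounded by $C\ell_j^{-s}$ and a function with $L^p$ norm at most $C$. The remaining balls thus contribute at most
$$CT\sum_{i>j}\ell_i^d+C\|w\|_{L^{p'}(\bigcup_{i>j}B^i)},$$
which tends to zero as $j\to\infty$. ∎

**Corollary 6.** *There is $\gamma_1>0$ such that, for every peak $(x,r)$ of height $g$ and every $B(y,4\rho)\subset B(x,R_0r)$,*
$$G(y,\rho)\lesssim\Sigma(B(y,4\rho))+g^{1+\gamma_1}.\tag{5.4}$$

*Proof.* Write $F=F(y,\rho)$, $a=a(y,\rho)$ and $\Sigma=\Sigma(B(y,4\rho))$. If $\Sigma\ge F$, use $G\lesssim F$.

Otherwise apply Lemma 5 with $T=2F$ and $E=B(y,2\rho)\cap\{\rho^d|w|>C_0T\}$. For a test function $\varphi$ in the definition of $G$, write
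$$\int w\cdot D(\Pi_\rho\varphi)=\int_Ew\cdot D(\Pi_\rho\varphi)+\int_{E^c}w\cdot D(\Pi(u)\varphi)+\int_{E^c}w\cdot Dz,$$
where $z=\sum_{\ell<\rho}(\Pi_{2\ell}-\Pi_\ell)\varphi$. The first two terms are $O(\Sigma)$. The third is $O(Fa+a^p)$ by (3.8).

Now (3.7) and (3.6) give $G\lesssim\Sigma+F^{1+\gamma/(p-1)}$. By (4.2), the last term is $O(g^{(d+s\gamma)/\tau})$. ∎

## 6. Selecting an annulus

**In §§6–7 we suppose, for a contradiction, that there are peaks of arbitrarily small radius.**

Given a peak $(x,r)$, take a family realizing at least half of $S(B(x,R_0r))$. By superadditivity, some member satisfies $S(B(x_i,R_0r_i))\le2g_i^\theta$. We can therefore fix peaks $(x_k,r_k)$ with $r_k\to0$ and heights $g_k\to0$ such that
$$S_k(O_k)\le2,\qquad\text{where }O_k=B(x_k,R_0r_k),\quad S_k=g_k^{-\theta}S.$$
Define the normalized flux
$$Q_k(y,\rho)=g_k^{-1}\big\langle Dv,\chi((\cdot-y)/\rho)\big\rangle\in\mathbb R^N.$$

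**Proposition 7.** *There are $c_1,C>0$ such that the following holds for every sufficiently small $\eta>0$. Along a subsequence, there are points $\xi_k$ and radii $r_k^-<r_k^+$ with $B(\xi_k,8r_k^+)\subset O_k$ and*
$$|Q_k(\xi_k,r_k^+)|\ge c_1,\qquad|Q_k(\xi_k,r_k^+)|-|Q_k(\xi_k,r_k^-)|\ge c_1\eta,\tag{6.1}$$
$$S_k\big(\{r_k^-/8<|x-\xi_k|<8r_k^+\}\big)\le C\eta.\tag{6.2}$$

*Proof.* **Step 1: blow-up limits are atomic.** Take any balls $B(y_k,4\rho_k)\subset O_k$ and rescale them to $B_4$. Let $\nu_k$ denote $g_k^{-1}Dv$ in these coordinates.

Let $O\subset B_2$ be open and $\varphi\in C_c^\infty(O)$. A partition of unity at a small scale $\ell$, together with (5.4), gives
$$|\langle\nu_k,\varphi\rangle|\lesssim\|[\varphi]_\ell\|_\infty\big(S_k(O)^{1/\theta}+\ell^{-n}g_k^{\gamma_1}\big).$$
So a subsequence converges in $\mathcal D'(B_2)$. Let $k\to\infty$ and then $\ell\to0$. The limit $\nu$ is a finite measure, and
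$$|\nu|(O)^\theta\lesssim\liminf_kS_k(O).$$

Cover $B_2$ by sets $O^i$, the intersections of $B_2$ with a lattice family of small equal balls. Then $\sum_i|\nu|(O^i)^\theta\lesssim1$. The nonatomic part $\nu^c$ therefore satisfies
$$|\nu^c|(B_2)\lesssim\max_i|\nu^c|(O^i)^{1-\theta}.$$
The right side tends to zero with the radius. Thus $\nu=\sum_i\alpha_i\delta_{z_i}$ with $\alpha_i\in\mathbb R^N$.

**Step 2: some limit is nonzero.** Rescale the ball in (4.4), for the $k$th peak, to $B_1$. By (4.1), (4.2), (4.5) and superadditivity, for $\ell\le1$,
$$\ell^{-d}\|G_0(\cdot,\ell)\|_{L^q(B_1)}\lesssim g_k\Big(\ell^{\tau-d}+\sum_{\ell\le\rho\le1}(\ell/\rho)^{\tau-d}\rho^{n/q-d}\Big).$$
The bracket is summable over $\ell\le1$. Hence a fixed finite number of terms in (4.4) already sum to at least $cg_k$.

It follows that there are balls $B(y_k,4\rho_k)\subset O_k$ with $G_0(y_k,\rho_k)\gtrsim g_k$. Their limit satisfies $\langle\nu,\zeta_0\rangle\ne0$, so it has an atom.

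**Step 3: an extremal ratio.** Call $(\alpha,\sigma)$ *admissible* if, along some subsequence, there are balls $B(y_k,4\rho_k)\subset O_k$ with
$$|Q_k(y_k,\rho_k)|\to\alpha,\qquad S_k(B(y_k,4\rho_k))\to\sigma.$$
By (5.4), $\alpha^\theta\lesssim\sigma\le2$. Fix $\vartheta\in(\theta,1)$. Let $\Lambda$ be the least constant such that $\alpha^\vartheta\le\Lambda\sigma$ for all admissible pairs. Then $\Lambda<\infty$. Small balls about the atom in Step 2 show that $\Lambda>0$.

Apply the definition of $\Lambda$ to small disjoint balls about finitely many atoms of any limit from Step 1. Letting the radii tend to zero, we obtain
$$\sum_i|\alpha_i|^\vartheta\le\Lambda\liminf_kS_k(B_4),\qquad|\alpha_i|^\vartheta\le\Lambda\liminf_kS_k(O)\quad\text{for open }O\ni z_i.\tag{6.3}$$
In particular,
$$\lim_k|Q_k(0,1)|\le\sum_i|\alpha_i|\le\Big(\max_i|\alpha_i|\Big)^{1-\vartheta}\Lambda\liminf_kS_k(B_4).\tag{6.4}$$

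Choose an admissible pair with $\alpha>0$ and $\alpha^\vartheta\ge(1-\eta)\Lambda\sigma$. Since $\alpha^\theta\lesssim\sigma$, we have $\alpha\ge c>0$ independently of $\eta$. Work in the corresponding rescaled coordinates. Let $z_*$ be a largest atom of the limit, and let $\alpha_*$ be the length of its coefficient. By (6.4),
$$\alpha_*\ge(1-C\eta)\alpha,\qquad\Lambda\sigma\le(1+C\eta)\alpha_*^\vartheta.\tag{6.5}$$

**Step 4: the inner scale.** Let $\rho_k'$ be the smallest radius for which some $B(y_k',4\rho_k')\subset B_4$ satisfies
$$|Q_k(y_k',\rho_k')|\ge(1-\eta)\alpha_*.$$
A smallest radius exists because, for fixed $k$, $Q_k(y,\rho)\to0$ uniformly as $\rho\to0$ by (4.1). The atom at $z_*$ shows that $\rho_k'\to0$.

Blow up these balls, and let $\alpha'$ be the length of a largest coefficient in the new limit. Minimality of $\rho_k'$ gives an upper bound, and (6.4)–(6.5) give a lower bound:
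$$(1-C\eta)\alpha_*\le\alpha'\le(1-\eta)\alpha_*.$$
Let $\xi_k$ be the position of this atom in the first rescaled coordinates. Then $\xi_k\to z_*$. Otherwise (6.3), applied to disjoint neighborhoods along a subsequence, would give $\alpha_*^\vartheta+(\alpha')^\vartheta\le\Lambda\sigma$. For small $\eta$ this contradicts (6.5).

Take $r_k^+=\ell$ and $r_k^-=\ell\rho_k'$, with $\ell$ fixed and sufficiently small. For large $k$,
$$|Q_k(\xi_k,r_k^+)|\ge(1-\eta/4)\alpha_*,\qquad|Q_k(\xi_k,r_k^-)|\le(1-3\eta/4)\alpha_*.$$
This gives (6.1). The left side of (6.2) is at most $S_k(B_4)-S_k(B(\xi_k,r_k^-/8))$. By (6.3) and (6.5), its upper limit is at most $\sigma-(\alpha')^\vartheta/\Lambda\le C\eta$. ∎

## 7. The length of the flux is almost conserved

**Proposition 8.** *For small $\eta$, the annuli of Proposition 7 satisfy*
$$\limsup_k\big||Q_k(\xi_k,r_k^+)|-|Q_k(\xi_k,r_k^-)|\big|\le C\eta^{1/\theta},$$
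*with $C$ independent of $\eta$.*

Since $\theta<1$, this contradicts (6.1). The rest of this section proves Proposition 8. All constants are independent of $\eta$ and $k$. We take $\eta$ small and then $k$ large.

### 7.1. Setup

Drop the index $k$ and translate $\xi_k$ to $0$. Write $r^\pm=2^{j_\pm}$, $Q_j=Q(0,2^j)$ and $\lambda=g^{1/(p-1)}$, so that $\lambda\to0$. For $j_-\le j\le j_+$ put
$$\delta_j=g^{-1}\Sigma(\{2^{j-3}<|x|<2^{j+3}\}).$$
By (6.2), (4.1), (4.2), and (5.4) with a partition of unity,
$$\delta:=\sum_j\delta_j\lesssim\eta^{1/\theta},\qquad|Q_j|\lesssim1,\qquad|Q_j-Q_{j-1}|\lesssim\delta_j+g^{\gamma_1}.\tag{7.1}$$

Let $J=\lceil(\log\lambda)^2\rceil$. Across at most $6J$ scales, $Q_j$ changes by $O(\delta)+o(1)$. We may therefore assume $j_+-j_->6J$. It suffices to compare $|Q_i|$ at the two ends of
$$\mathcal J=[j_-+3J,\ j_+-3J]\cap\mathbb Z.$$

For a large fixed $C_2$, set
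$$\mathcal G=\{x:2^{j_-+J}<|x|<2^{j_+-J},\ |x|^d|w(x)|\le C_2g\},$$
$$Z=\lambda^{-1}|x|^sf1_{\mathcal G},\qquad Y=g^{-1}|x|^dw1_{\mathcal G}=|Z|^{p-2}Z.$$
Both $Y$ and $Z$ are uniformly bounded.

Let $\mathcal A_j=\{2^{j-1}\le|x|\le2^{j+1}\}$. Suppose $j_-+2J\le j\le j_+-2J$, and let $B$ be a ball of radius $2^{j-6}$ centred in $\mathcal A_j$. By (4.2), its value of $F$ is $O(g+2^{-Jd}g^{d/\tau})=O(g)$. Hence, for large $C_2$,
$$\text{Lemma 5 applies to }B\text{ with }T\simeq g,\quad E=2B\setminus\mathcal G,\quad\Sigma\le g\delta_j.\tag{7.2}$$

Fix an integer $M\ge p+1$, let $\kappa=\frac12\min(1,s,d)$, and define
$$\Delta_i=\lambda^M+\sum_j2^{-\kappa|i-j|}\delta_j.$$

### 7.2. Linear estimates on dyadic annuli

Let $\zeta=\chi(\cdot/2)-\chi$. The functions $\zeta(2^{-j}\cdot)$ form a partition of unity on $\mathbb R^n\setminus\{0\}$. For $\sigma\in\{s,0,-s\}$, write $\phi=\mathcal O^\sigma(\varepsilon)$ if
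$$\|\zeta\,\phi(2^j\cdot)\|_{H^{\sigma,b}}\le C\varepsilon(1+|j|)^C2^{\kappa|j|}\qquad(j\in\mathbb Z).$$
We call the left side the $j$th norm of $\phi$.

Write $\phi=\mathcal O^X(\varepsilon)$ if $\|\zeta\phi(2^j\cdot)\|_X\le C\varepsilon(1+|j|)^C$ for all $j$. Define $\mathcal O^\infty(\varepsilon)$ in the same way with the $C^K$ norm. In all these bounds, $\zeta$ may be replaced by any other fixed function in $C_c^\infty(\mathbb R^n\setminus\{0\})$. Since $b<p<b'$, we have $H^{s,b'}\subset X\subset H^{s,b}$ for functions with fixed compact support.

On $\mathbb R^n\setminus\{0\}$ define the dilation-invariant operators
$$\mathcal T\phi=|x|^sD\phi,\qquad\mathcal T^*\phi=|x|^nD(|x|^{-d}\phi).$$

**Lemma 9.** *In (b) and (c), let $\phi$ be the sum of a bounded function and a polynomial in $\log|x|$.*

*(a) $\mathcal T$ maps $\mathcal O^s(\varepsilon)$ to $\mathcal O^0(\varepsilon)$, and $\mathcal T^*$ maps $\mathcal O^0(\varepsilon)$ to $\mathcal O^{-s}(\varepsilon)$.*

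*(b) If $D\phi\in L^1_{\rm loc}(\mathbb R^n)$ and $\mathcal T\phi=\mathcal O^0(\varepsilon)$, then $\phi=\mathrm{const}+\mathcal O^s(\varepsilon)$. If moreover $|\mathcal T\phi|\lesssim\varepsilon$, then $\phi=\mathrm{const}+\mathcal O^X(\varepsilon)$.*

*(c) If $\mathcal T^*\phi=\mathcal O^{-s}(\varepsilon)$, then $\phi=\mathrm{const}+\mathcal O^0(\varepsilon)$.*

*(d) $\mathcal O^X(\varepsilon)\,\mathcal O^s(\varepsilon')=\mathcal O^s(\varepsilon\varepsilon')$, and $\mathcal O^s(\varepsilon)\,\mathcal T^*Y=\mathcal O^{-s}(\varepsilon)$.*

*Proof.* (a) Decompose the function by the partition of unity. By (F1), its $l$th piece contributes to the $j$th norm of the image at most $C2^{-s|j-l|}$ times its own norm. Sum in $l$.

(b) Let $\varepsilon_l$ be the $l$th norm of $\mathcal T\phi$, and put $\phi^l=I*(\zeta(2^{-l}\cdot)D\phi)$. For $l>0$, subtract from $\phi^l$ its value at $0$.

The local mapping property $I*:L^b\to H^{s,b}$ and the kernel bounds for $I$ show that the $j$th norm of $\phi^l$ is $O(\varepsilon_l)$ if $l$ lies between $0$ and $j$. Otherwise it is $O(2^{-2\kappa|j-l|}\varepsilon_l)$. Thus $\sum_l\phi^l=\mathcal O^s(\varepsilon)$.

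The difference $\phi-\sum_l\phi^l$ is annihilated by $D$ on $\mathbb R^n$, so it is a polynomial. It has sublinear growth, so it is constant. For the last assertion, repeat the argument with exponent $b'$ and $\varepsilon_l\lesssim\varepsilon$.

(c) Let $\varepsilon_l$ be the $l$th norm of $\mathcal T^*\phi$. Take $z$ supported in $\mathcal A_0$ with $\|z\|_{b'}\le1$ and $\int|x|^{-d}z=0$. Then $\varphi=I*z$ is smooth near $0$, vanishes at $0$, and decays like $|x|^{-d}$. Hence $\|\zeta\varphi(2^l\cdot)\|_{H^{s,b'}}\lesssim2^{-2\kappa|l|}$, and
$$\Big|\int|x|^{-d}\phi\, z\Big|=\Big|\sum_l\int|x|^{-d}\phi\,D(\zeta(2^{-l}\cdot)\varphi)\Big|\lesssim\sum_l2^{-2\kappa|l|}\varepsilon_l.$$
To justify the equality, apply (F1) to the parts of $\varphi$ inside a small radius $r$ and outside a large radius $R$. Up to powers of logarithms, they contribute $O(r)$ and $O(R^{-d})$.

By duality and scaling, $\phi(2^j\cdot)$ is within $C\sum_l2^{-2\kappa|j-l|}\varepsilon_l$ of a constant in $L^b(\mathcal A_0)$. Consecutive annuli overlap, so these constants can be compared by telescoping. This proves (c).

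(d) The first assertion is (F3). For the second, let $z=\mathcal O^s(\varepsilon)$ and rescale the $j$th annulus to $\mathcal A_0$. Since $Y$ is bounded,
$$\Big|\int|x|^{-d}Y\,D(|x|^n\zeta z\varphi)\Big|\lesssim\|\zeta z\varphi\|_{H^{s,b}}\lesssim\|\zeta z\|_{H^{s,b}}\|\varphi\|_{H^{s,b'}}.$$
Duality completes the proof. ∎

We will use the following consequence of (F3) and (d). Let $\Phi\in C_c^\infty$, let $\phi,\phi'$ be $\mathcal O^X(1)$, and suppose $\phi-\phi'=\mathcal O^s(\varepsilon)$. Then
$$\Phi(\phi)-\Phi(\phi')=\mathcal O^s(\varepsilon).\tag{7.3}$$
This improves to $\mathcal O^s(\lambda\varepsilon)$ if both functions equal $u_0+\mathcal O^X(\lambda)$ for a constant $u_0$ with $d\Phi(u_0)=0$. Both statements follow by integrating $d\Phi$ along the segment from $\phi'$ to $\phi$.

### 7.3. Polynomials in $\log|x|$

The classical Fourier transform formula for powers of $|x|$ gives
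$$D|x|^z=\mathfrak m(z)|x|^{z-s},\qquad\mathfrak m(z)=2^s\frac{\Gamma(\frac{n+z}2)\Gamma(\frac{s-z}2)}{\Gamma(\frac{n+z-s}2)\Gamma(-\frac z2)}.$$
This holds on $\mathbb R^n$ for $-d<\operatorname{Re}z<s$, and off the origin for $-n<\operatorname{Re}z<s$. Near zero, $\mathfrak m(z)=\sum_{l\ge1}\mathfrak m_lz^l$ with $\mathfrak m_1\ne0$. Also $\mathfrak m(z-d)=\mathfrak m(-z)$.

Put $t=\log|x|$. Differentiating in $z$ shows that, on polynomials in $t$,
$$\mathcal T=\mathfrak m(\partial_t),\qquad\mathcal T^*=\mathfrak m(-\partial_t).\tag{7.4}$$

A *slow polynomial* is a polynomial in $\lambda t$ whose degree and coefficients are uniformly bounded. We need two facts.

- The operators $\lambda^{-1}\mathcal T$ and $\lambda^{-1}\mathcal T^*$ preserve slow polynomials and have right inverses on them. This follows from (7.4) and $\mathfrak m_1\ne0$.
- If $P$ is slow and $\Phi\in C_c^\infty$, Taylor's formula writes $\Phi(P)$ as a slow polynomial plus $\mathcal O^\infty(\lambda^{M+1})$.

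### 7.4. Expansion of the solution at one scale

Fix $i\in\mathcal J$, rescale so that $i=0$, and write $\Delta=\Delta_i$. We claim that
$$|x|^sf1_{\mathcal G^c}=\mathcal O^0(\lambda\Delta),\qquad|x|^dw1_{\mathcal G^c}=\mathcal O^0(g\Delta),\qquad\Pi(u)\mathcal T^*Y=\mathcal O^{-s}(\Delta).\tag{7.5}$$

For $|j|>J$, the $j$th norms of all three left sides are $O(1)$. This follows from $f\in L^p$ and the proof of Lemma 9(d). It suffices because $2^{\kappa J}\lambda^M$ eventually exceeds any fixed negative power of $\lambda$.

For $|j|\le J$, use (7.2) and $\delta_j\le2^{\kappa|j|}\Delta$. The first two bounds follow from (5.1). For the third, rescale $\mathcal A_j$ to $\mathcal A_0$ and take $\|\varphi\|_{H^{s,b'}}\le1$. Split the tangent function $|x|^n\zeta\,\Pi(u)\varphi$ among boundedly many balls from (7.2), and apply (5.2). Replacing each domain $E^c$ by $\mathcal G$ costs at most $C\int_{\mathcal G^c}|w|(1+|x|)^{-n-s}$. The second bound in (7.5) controls this tail. The claim follows.

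Let $\tilde u=I*(f1_{\mathcal G})+\mathrm{const}$. By Lemma 9(b), the constant and a point $u_0$ can be chosen so that
$$\mathcal T\tilde u=\lambda Z,\qquad u-\tilde u=\mathcal O^s(\lambda\Delta),\qquad\tilde u=u_0+\mathcal O^X(\lambda).\tag{7.6}$$
These bounds imply $\operatorname{dist}(u_0,\mathcal N)\lesssim\lambda$, so we may take $u_0\in\mathcal N$. Put $\Pi_0=\Pi(u_0)$. From $u=\pi(u)$, (7.3), (7.5) and Lemma 9(d),
$$\tilde u-\pi(\tilde u)=\mathcal O^s(\lambda\Delta),\qquad d\pi(\tilde u)^T\,\mathcal T^*Y=\mathcal O^{-s}(\Delta).\tag{7.7}$$

**Lemma 10.** *Suppose $|Q_i|\ge c_1/2$. There are slow polynomials $U,W$ such that*
$$\tilde u=U+\mathcal O^s(\lambda\Delta),\qquad Y=W+\mathcal O^0(\Delta),\qquad W|_{t=0}=c_0Q_i+O(\lambda+\Delta).$$

*Proof.* Put $\varepsilon_l=\lambda^l+\Delta$ within this proof. We show by induction on $l\le M$ that there are slow polynomials with
$$\tilde u=U+\mathcal O^s(\lambda\varepsilon_l),\qquad Y=W+\mathcal O^0(\varepsilon_l).\tag{7.8}$$
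For $l=0$, take $U=u_0$ and $W=0$. Assume (7.8) for some $l<M$. By (7.6), $U=u_0+\mathcal O^\infty(\lambda)$.

*The normal part of $Z$.* The differential of $\Pi_0^\perp\pi$ vanishes at $u_0$. So (7.7) and the improved form of (7.3) give
$$\Pi_0^\perp\tilde u=\Pi_0^\perp\pi(U)+\mathcal O^s(\lambda\varepsilon_{l+1}).$$
Expand $\pi(U)$ and apply $\lambda^{-1}\mathcal T$. Then $\Pi_0^\perp Z$ is a slow polynomial plus $\mathcal O^0(\varepsilon_{l+1})$.

*The tangential part of $Y$.* Write
$$\begin{aligned}\Pi_0\mathcal T^*Y={}&d\pi(\tilde u)^T\mathcal T^*Y+(d\pi(U)-d\pi(\tilde u))^T\mathcal T^*Y\\&+(\Pi_0-d\pi(U)^T)\mathcal T^*(Y-W)+(\Pi_0-d\pi(U)^T)\mathcal T^*W.\end{aligned}$$
The first term is $\mathcal O^{-s}(\Delta)$. The next two are $\mathcal O^{-s}(\lambda\varepsilon_l)$. The last is $\lambda$ times a slow polynomial, up to $\mathcal O^\infty(\lambda^{M+1})$. Invert $\mathcal T^*$ on this polynomial and apply Lemma 9(c). Then $\Pi_0Y$ is a slow polynomial plus $\mathcal O^0(\varepsilon_{l+1})$. The constant of integration is bounded because $Y$ is.

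*The leading coefficient.* When $l=0$, these two computations give
$$\Pi_0^\perp Z=\mathcal O^0(\lambda+\Delta),\qquad\Pi_0Y=y_0+\mathcal O^0(\lambda+\Delta)$$
for some $y_0\in T_{u_0}\mathcal N$. By (7.5) and (7.6), it follows that $g^{-1}|x|^dv=y_0+\mathcal O^0(\lambda+\Delta)$. Since $\int I\,D\chi=1$, we obtain
$$y_0=c_0Q_i+O(\lambda+\Delta).$$
In particular, $|y_0|$ is bounded below.

*Recovering $Y$ and $Z$.* Consider
$$\Theta(z)=|z|^{p-2}\Pi_0z+\Pi_0^\perp z.$$
If $\Theta(z)=\Theta(z')$, then $(|z|^{p-2}z-|z'|^{p-2}z')\cdot(z-z')=0$, so $z=z'$. The infinitesimal version of this argument shows that $d\Theta$ is invertible away from zero. Also $\Theta$ is proper. It is therefore a homeomorphism of $\mathbb R^N$ and a diffeomorphism off zero.

We have shown that $\Theta(Z)=P+\mathcal O^0(\varepsilon_{l+1})$ for a slow polynomial $P$. Comparison with the case $l=0$ gives $P(0)=y_0+O(\lambda+\Delta)$. Thus $|P(0)|\ge c$ for a fixed $c>0$.

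Choose $\Xi\in C_c^\infty$ equal to $(\Theta^{-1},|\Theta^{-1}|^{p-2}\Theta^{-1})$ on $\{c/4\le|y|\le C\}$, where $C$ exceeds $|y_0|$ and $\sup|\Theta(Z)|$. Then, pointwise,
$$|(Z,Y)-\Xi(P)|\lesssim|\Theta(Z)-P|+|\lambda t|^{M+1}.$$
If $|\Theta(Z)|\ge c/4$, this follows because $\Xi$ is Lipschitz. Otherwise, either $|\Theta(Z)-P|\ge c/4$, or $|P|<c/2$ and hence $|\lambda t|\gtrsim1$. In both cases it suffices that the left side is bounded.

Expanding $\Xi(P)$ shows that $Z$ and $Y$ are slow polynomials up to $\mathcal O^0(\varepsilon_{l+1})$. Since $y_0\in T_{u_0}\mathcal N$, the second component of $\Xi(y_0)$ is $y_0$. So the new polynomial for $Y$ has constant term $y_0+O(\lambda+\Delta)$.

Finally, invert $\lambda^{-1}\mathcal T$ on the polynomial for $Z$ and use Lemma 9(b). This proves (7.8) for $l+1$. Since $\varepsilon_M\le2\Delta$, the lemma follows. ∎

### 7.5. The Pohozaev identity

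For the polynomials of Lemma 10, define
$$\mathcal H(t)=\frac{|W|^{p'}}{p'}+\frac1\lambda\sum_{l\ge2}\mathfrak m_l\sum_{j=1}^{l-1}(-1)^jW^{(j)}\cdot U^{(l-j)}.$$
The sum is finite. This is the Ostrogradsky Hamiltonian associated with the radial form of the energy. Differentiating, the inner sums telescope, and (7.4) gives
$$\mathcal H'=W'\cdot\big(|W|^{p'-2}W-\lambda^{-1}\mathcal TU\big)-\lambda^{-1}U'\cdot\mathcal T^*W.\tag{7.9}$$

We estimate this on $|t|\le1$. There $|W|$ is bounded above and below, while $Y$ is bounded. Hence
$$\big||W|^{p'-2}W-Z\big|\lesssim|W-Y|.$$
Also $Z-\lambda^{-1}\mathcal TU=\mathcal O^0(\Delta)$. So the first term in (7.9) has $L^1(-1,1)$ norm $O(\Delta)$.

For the second term, (7.3), (7.7) and Lemmas 9 and 10 give
$$U-\pi(U)=\mathcal O^s(\lambda\Delta),\qquad d\pi(U)^T\mathcal T^*W=\mathcal O^{-s}(\Delta).$$
Each left side is a polynomial in $t$ of bounded degree plus $\mathcal O^\infty(\lambda^{M+1})$. All norms on such polynomials are equivalent. The same bounds therefore hold in $C^1([-1,1])$. Differentiating the first and using the second,
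$$\lambda^{-1}U'\cdot\mathcal T^*W=\lambda^{-1}U'\cdot d\pi(U)^T\mathcal T^*W+O(\Delta)=O(\Delta).$$
Thus $\mathcal H$ oscillates by $O(\Delta)$ on $[-1,1]$.

Call $i\in\mathcal J$ *nondegenerate* if $|Q_i|\ge c_1/2$. For such $i$, let $\mathcal H_i$ be the value $\mathcal H(0)$ constructed at scale $i$. Since $U$ and $W$ are slow,
$$\mathcal H_i=\frac{|c_0Q_i|^{p'}}{p'}+O(\lambda+\Delta_i).\tag{7.10}$$

Suppose $i$ and $i-1$ are both nondegenerate. Their polynomials approximate the same functions $u$ and $Y$, and $\Delta_{i-1}\simeq\Delta_i$. Write them in the variable $t$ of scale $i$. By equivalence of norms, the two versions of $\lambda^{-1}U$ have coefficients differing by $O(\Delta_i)$, and so do the two versions of $W$. Together with the oscillation bound, this gives
$$|\mathcal H_i-\mathcal H_{i-1}|\lesssim\Delta_i.\tag{7.11}$$

Lemma 10 also gives $\int_{\mathcal A_i}|f|^p\gtrsim\lambda^p$ at every nondegenerate index. So there are at most $C\lambda^{-p}$ such indices, and
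$$\sum_{i\text{ nondegenerate}}\Delta_i\lesssim\delta+\lambda^{M-p}\lesssim\delta+\lambda.\tag{7.12}$$

Let $i_+=\max\mathcal J$. By (6.1) and (7.1), $|Q_{i_+}|\ge\frac34c_1$. If all indices from $i$ to $i_+$ are nondegenerate, then (7.10)–(7.12) give
$$\big||Q_i|-|Q_{i_+}|\big|\lesssim\delta+\lambda.$$
By (7.1), it follows that $|Q_{i-1}|\ge c_1/2$. Downward induction proves the displayed bound throughout $\mathcal J$. Adding back the $3J$ scales at each end proves Proposition 8. ∎

## 8. Proof of Theorem 1

Propositions 7 and 8 give $c_1\eta\le C\eta^{1/\theta}$ for all small $\eta$, which is impossible. Hence there is $r_1\le r_0$ such that no peak has radius at most $r_1$.

It follows that $\Sigma(B(y,\rho))=0$ for all $y$ and $\rho\le r_1$. By (4.5), $e(y,\ell)\lesssim\ell^\tau$ uniformly. Campanato's criterion shows that $v$ is uniformly Hölder continuous with exponent $\tau-d$. By (4.6) and (3.6), $f$ is bounded, and so is $H$. Therefore $\|u_\ell-u_{2\ell}\|_\infty\lesssim\ell^s$, and $u$ is uniformly Hölder continuous.

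Next, (3.4) gives
$$\|f^\perp-\Pi^\perp(u)D\pi(u_r)\|_\infty\lesssim r^{s\gamma}.$$
We also have $|D\pi(u_r)|\lesssim r^{-s}$ and $|\nabla D\pi(u_r)|\lesssim r^{-s-1}$. Choosing $r$ comparable to a small power of $|x-y|$ shows that $f^\perp$ is uniformly Hölder continuous.

Finally, use the monotonicity inequality for $z\mapsto|z|^{p-2}z$ on bounded sets, and split the inner product by $\Pi(u(x))$:
$$\begin{aligned}|f(x)-f(y)|^{\max(2,p)}&\lesssim(w(x)-w(y))\cdot(f(x)-f(y))\\&\lesssim|v(x)-v(y)|+|f^\perp(x)-f^\perp(y)|+|u(x)-u(y)|.\end{aligned}$$
Thus $f$ is uniformly $\varepsilon_0$-Hölder continuous, with $\varepsilon_0$ depending only on $n$ and $s$. Since $\int\psi=0$,
$$\|u_\ell-u_{2\ell}\|_\infty=\ell^s\|\psi_\ell*f\|_\infty\lesssim\ell^{s+\varepsilon_0}.$$
As $u$ is bounded, this says that $u\in C^{s+\varepsilon_0}(\mathbb R^n)$. ∎
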